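\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainresult}{Theorem}
\newtheorem{maincorollary}[mainresult]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sbar}{\overline S}

\title[K-semistable surfaces with unbounded K-energy]
{K-semistable ruled surfaces with K-energy unbounded from below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that K-semistability of a polarized manifold does not imply that the Mabuchi K-energy is bounded from below. The counterexamples are explicit blowups of unstable ruled surfaces over a curve of genus eight. On each of them, the polarization contains K\"ahler metrics whose scalar curvature is arbitrarily close to a constant in the uniform norm, while the K-energy has infimum $-\infty$. The general example carries no holomorphic vector field. For the examples with a $\C^*$-action, we further prove that the K-energy diverges at an exactly logarithmic rate. Products give counterexamples in every dimension at least two.
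\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

The existence of a constant scalar curvature K\"ahler (cscK) metric in a given class is governed by the Mabuchi K-energy \cite{CC21}. The Yau--Tian--Donaldson programme seeks to read the behavior of this functional from algebraic degenerations. Coercivity has recently been characterized in such terms \cite{BJ25,DZ25}; see also \cite{Tru26}. These results do not decide the borderline case, namely when the K-energy is bounded from below.

Let \((X,H)\) be a polarized manifold. Denote by \(\M\) the K-energy of \(c_1(H)\) and by \(\Sbar\) the average scalar curvature. Consider the following conditions:
\begin{enumerate}[label=\textup{(\alph*)}]
\item \(\M\) is bounded from below;
\item \(\inf_{\omega\in c_1(H)}\|S(\omega)-\Sbar\|_{L^2}=0\);
\item \((X,H)\) is K-semistable.
\end{enumerate}
Each of (a) and (b) implies (c), by \cite{BHJ19} and \cite{Don05} respectively. The implication (c)\(\Rightarrow\)(a) is the semistable form of the Yau--Tian--Donaldson conjecture. It was proved by Li \cite{Li17} for Fano manifolds with \(H=-K_X\). For general polarizations, Chen \cite{Che08} and Tosatti \cite{Tos12} obtained (a) for manifolds which degenerate smoothly to a cscK manifold. Chen and Cheng \cite{CC18} raised the analogous question with (c) replaced by geodesic semistability, that is, by nonnegativity of the asymptotic slope of \(\M\) along all finite energy geodesic rays. To our knowledge, no counterexample to either form was known.

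We show that both forms fail, already for surfaces, and that (b) does not imply (a) either. Let \(\Sigma\) be a compact Riemann surface of genus \(8\), and let \(Y\to\Sigma\) be a geometrically ruled surface with a section \(C\) satisfying \(C^2=-4\). Thus \(Y\) is the projectivization of an unstable bundle, and \(C\) is its Harder--Narasimhan section. Choose \(q_1,\ldots,q_8\in Y\setminus C\) lying over distinct points \(p_1,\ldots,p_8\in\Sigma\). Blow up each \(q_i\), and then the point where the exceptional curve meets the strict transform of the fibre. We obtain a surface \(\pi:X\to\Sigma\) with
\[
 \pi^*p_i=R_i+2D_i+R_i',\qquad R_i^2=(R_i')^2=-2,\qquad D_i^2=-1,
\]
where \(R_i\) is the strict transform of the fibre. With \(F\) a smooth fibre, define
\begin{equation}\label{eq:H}
 H:=4C+2F+\sum_{i=1}^8(2R_i+D_i).
\end{equation}
We call \(X\) \emph{split} if some section of \(Y\) disjoint from \(C\) passes through all the \(q_i\). The main result is the following.

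\begin{mainresult}\label{thm:main}
For every choice of the data above, \(H\) is ample, \(\Sbar=-3\), and the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every \(\eps>0\), there is a K\"ahler metric \(\omega\in c_1(H)\) with
\[
 \sup_X|S(\omega)-\Sbar|<\eps.
\]
Consequently, \((X,H)\) is K-semistable and geodesically semistable.
\item The K-energy of \(c_1(H)\) is not bounded from below.
\item If \(X\) is not split, which is the case for general \(q_1,\ldots,q_8\), then \(X\) has no nonzero holomorphic vector field.
\end{enumerate}
\end{mainresult}

On the split surfaces we also determine the rate of divergence. Here \(J\) is the Aubin functional, normalized as in Section~\ref{sec:functionals}, and the infimum is taken over all K\"ahler potentials.

\begin{mainresult}\label{thm:rate}
If \(X\) is split, then
\[
 \inf\{\M(\varphi):J(\varphi)\le R\}=-12\log R+O(1)\qquad\text{as }R\to\infty.
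\]
\end{mainresult}

Theorem~\ref{thm:rate} by itself shows that the split surfaces satisfy (c) and not (a), and its proof uses no existence theorem for cscK-type equations. Since every curve has a metric of constant curvature, the range of dimensions in the next statement is optimal.

\begin{maincorollary}\label{cor:all-dimensions}
For every \(n\ge2\), there is a polarized manifold of dimension \(n\), without nonzero holomorphic vector fields, which satisfies \textup{(b)} and \textup{(c)} but not \textup{(a)}.
\end{maincorollary}

These results concern the semistable conjecture only; we do not claim that the examples are K-polystable.

\vspace{2mm}

The method is taken from Sha's work on positive scalar curvature K\"ahler cones \cite{Sha26}. There, a ruled surface, possibly blown up away from its Harder--Narasimhan section, is degenerated to its split model by scaling the extension class. The scalar curvature of a split ruled surface is controlled by a momentum profile \cite{HS02}, and a strict inequality for the scalar curvature is carried back to the original surface by openness. We follow the same three steps. The new point is to arrange the blowups so that the profile \(G\) forced by the cscK equation is nonnegative and vanishes on a whole interval:
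\begin{equation}\label{eq:G}
 G(x)=
 \begin{cases}
 0,&|x|\le1,\\
 2(|x|-1)^2(2-|x|),&1\le|x|\le2.
 \end{cases}
\end{equation}
Nonnegativity of \(G\) leads to semistability. On the other hand, stretching the metric over \([-1,1]\) by a factor \(t\) leaves the linear part of the K-energy unchanged and lowers the entropy by \(12\log t+O(1)\).

Several other ingredients have precedents. The splitting of the K-energy into a linear and a logarithmic term is due to Donaldson \cite{Don02} for toric manifolds, and appears for projective bundles in \cite{ACGT08}, where the profiles are polynomials and have isolated zeros. Regions of cylindrical type occur in the decompositions studied in \cite{Don02,Sze08,Sze09}. Our pattern of blowups is that of a parabolic weight \(1/2\) in \cite{RS05}. The comparison of K-energies along a smooth degeneration goes back to \cite{Che08,Tos12}, where it is used to prove lower bounds.

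\subsection*{Organization of the paper}
Section~\ref{sec:preliminaries} describes the surfaces, recalls the energy functionals, and proves the deformation lemma. Section~\ref{sec:split} computes the K-energy of a split surface in momentum coordinates and proves Theorem~\ref{thm:rate}. Section~\ref{sec:almost-csck} constructs metrics of almost constant scalar curvature and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:all-dimensions}. Appendix~\ref{app:symmetrization} contains the symmetrization argument used for Theorem~\ref{thm:rate}.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Geometry of the surfaces}\label{sec:surfaces}

The complement \(Y\setminus C\) is an affine bundle over \(\Sigma\). It has local fibre coordinates related by
\begin{equation}\label{eq:affine}
 w_\alpha=g_{\alpha\beta}w_\beta+b_{\alpha\beta},
\end{equation}
where the \(g_{\alpha\beta}\) define a line bundle \(N\) of degree \(-C^2=4\).

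\begin{lemma}\label{lem:geometry}
The divisor \(H\) is ample, with \(H^2=40\) and \(K_X\cdot H=60\). The space of holomorphic vector fields on \(X\) has dimension one if \(X\) is split, and is zero otherwise. For general \(q_1,\ldots,q_8\), the surface \(X\) is not split.
\end{lemma}

\begin{proof}
The curves \(C,R_i,D_i,R_i'\) form a chain in this order. Hence
\begin{equation}\label{eq:degrees}
 H\cdot C=2,\qquad H\cdot F=4,\qquad H\cdot R_i=H\cdot D_i=H\cdot R_i'=1,
\end{equation}
and \(H^2=8+8+24=40\). An irreducible curve which is neither \(C\) nor contained in a fibre meets \(F\), and is not a component of \eqref{eq:H}. Thus \(H\) is ample by the Nakai--Moishezon criterion. By adjunction, \(K_X\) has degrees \(18,-2,0,-1\) on \(C,F,R_i,D_i\), so \(K_X\cdot H=72-4-8=60\).

A holomorphic vector field on \(X\) descends to a field on \(Y\) vanishing at the \(q_i\). This field is vertical since \(\Sigma\) has genus at least two, and is tangent to \(C\) since \(C^2<0\). It therefore has the form \((\lambda w_\alpha+b_\alpha)\partial/\partial w_\alpha\), where \(\lambda\) is a global function on \(\Sigma\), hence a constant. If \(\lambda=0\), then \((b_\alpha)\) is a section of \(N\) with eight zeros, and so vanishes. If \(\lambda\ne0\), the zeros of the field in \(Y\setminus C\) form a section through all the \(q_i\). Conversely, such a section identifies \(Y\setminus C\) with \(N\), and scalar multiplication lifts to \(X\). Finally, the sections disjoint from \(C\) form a family of dimension at most \(h^0(N)\le5<8\).
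\end{proof}

\subsection{The K-energy and lower bounds for the scalar curvature}\label{sec:functionals}

In this subsection and in Lemma~\ref{lem:deformation}, \((X,H)\) is any polarized manifold of dimension \(n\). We write \(dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\), so that \(\Ric(\omega)=-dd^c\log\omega^n\) represents \(c_1(X)\). The scalar curvature is defined by \(S(\omega)\,\omega^n=n\Ric(\omega)\wedge\omega^{n-1}\). For our surfaces, Lemma~\ref{lem:geometry} gives \(\Sbar=-2\cdot60/40=-3\).

Fix a K\"ahler form \(\omega\in c_1(H)\). For a K\"ahler potential \(\varphi\), put \(\omega_\varphi=\omega+dd^c\varphi\) and \(dV_\varphi=\omega_\varphi^n/n!\). If \(\Theta\) is a closed \((1,1)\)-current, the functionals \(E\), \(E^\Theta\) and \(\M\) vanish at \(0\) and have first variations
\[
 \int_X\dot\varphi\,dV_\varphi,\qquad
 \int_X\dot\varphi\,\Theta\wedge\frac{\omega_\varphi^{n-1}}{(n-1)!},\qquad
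 -\int_X\dot\varphi\,\bigl(S(\omega_\varphi)-\Sbar\bigr)\,dV_\varphi,
\]
respectively. We set \(J(\varphi)=\int_X\varphi\,dV_0-E(\varphi)\). By compactness of normalized \(\omega\)-plurisubharmonic functions,
\begin{equation}\label{eq:E-J}
 -E(\varphi)\le J(\varphi)+O(1)\qquad\text{if }\sup_X\varphi=0.
\end{equation}
A change of reference metric alters \(\M\) by a constant and \(J\) by a bounded amount. The Chen--Tian formula \cite{Che00} reads
\begin{equation}\label{eq:Chen-Tian}
 \M(\varphi)=\int_X\log\frac{dV_\varphi}{\Omega}\,dV_\varphi+\Sbar E(\varphi)-E^{\Ric\Omega}(\varphi)+\mathrm{const},
\end{equation}
where \(\Omega=dV_0\) and \(\Ric\Omega=-dd^c\log\Omega\). It remains valid for \(\Omega=e^{-\rho}dV_0\) with \(\rho\in L^1\), because \(E^{dd^c\rho}(\varphi)=\int_X\rho\,(dV_\varphi-dV_0)\).

The next lemma is a form of the principle, used in \cite{Sha26,Sha26b}, that a lower bound for the scalar curvature controls a shifted K-energy.

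\begin{lemma}\label{lem:semistable}
Suppose that for every \(\eps>0\) there is a K\"ahler metric in \(c_1(H)\) with \(S\ge\Sbar-\eps\). Then \(\M+\eps J\) is bounded from below for every \(\eps>0\). The latter property implies that \((X,H)\) is K-semistable and geodesically semistable.
\end{lemma}

\begin{proof}
Take a metric with \(S\ge\Sbar-\eps\) as the reference, and let \(\sup_X\varphi=0\). Let \(\varphi_t\) be the weak geodesic from \(0\) to \(\varphi\). Convexity in \(t\) gives \(\dot\varphi_0\le\varphi\le0\). Since \(tE(\varphi)=E(\varphi_t)\le\int_X\varphi_t\,dV_0\), we also have \(\int_X\dot\varphi_0\,dV_0\ge E(\varphi)\). By \cite{BB17}, the K-energy is convex along \(\varphi_t\), and its initial slope is at least \(\int_X(\Sbar-S(\omega))\dot\varphi_0\,dV_0\). Hence \(\M(\varphi)\ge\eps E(\varphi)\), and \eqref{eq:E-J} proves the first assertion.

The slope formulas of \cite{BHJ19} now give \(\M^{\NA}+\eps J^{\NA}\ge0\) on every normal ample test configuration, so \(\M^{\NA}\ge0\). The Donaldson--Futaki invariant is at least \(\M^{\NA}\) \cite{BHJ17}, which proves K-semistability. The bound for \(\M+\eps J\) extends to finite energy potentials by approximation with convergent entropy \cite{BDL17}. Since \(J\) grows at most linearly along a geodesic ray, the asymptotic slope of \(\M\) is nonnegative.
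\end{proof}

\subsection{Degeneration to the split surface}\label{sec:degeneration}

Part (i) of the following lemma is the openness argument of \cite[Lemma~2.2]{Sha26}.

\begin{lemma}\label{lem:deformation}
Let \((\mathcal X,\mathcal H)\to\C\) be an ample test configuration for \((X,H)\) which is a holomorphic submersion, with central fibre \((X_0,H_0)\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(c_1(H_0)\) contains a K\"ahler metric with \(\sup|S-\Sbar|<\eps\), then so does \(c_1(H)\).
\item If the K-energy of \(c_1(H_0)\) is invariant under the \(\C^*\)-action and unbounded from below, then the K-energy of \(c_1(H)\) is unbounded from below.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth Hermitian metric on \(\mathcal H\) whose curvature restricts to a K\"ahler form \(\omega_0\) on \(X_0\), and let \(\omega_\tau\) be the restriction of the curvature to the fibre \(X_\tau\). Extend a given K\"ahler potential \(\varphi\) on \(X_0\) to a smooth function on \(\mathcal X\). In a smooth trivialization of the family, the complex structures and the forms \(\omega_\tau+dd^c\varphi\) depend smoothly on \(\tau\). So these forms are K\"ahler for small \(\tau\), and their scalar curvatures converge uniformly as \(\tau\to0\). The action gives isomorphisms \(a_\tau:(X,H)\to(X_\tau,\mathcal H|_{X_\tau})\) for \(\tau\ne0\), which proves (i).

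For (ii), regard \(\M\) as a function of the K\"ahler form on \(X\). Let \(\vartheta\in C^\infty(\mathcal X)\) be the derivative of the weight of the Hermitian metric under the action of \(e^{-t}\) at \(t=0\). For small \(\tau=e^{-t}\),
\[
 \frac{d}{dt}\M(a_\tau^*\omega_\tau)=-\int_{X_\tau}\vartheta\,\bigl(S(\omega_\tau)-\Sbar\bigr)\frac{\omega_\tau^n}{n!}.
\]
The right-hand side is smooth in \(\tau\) up to \(\tau=0\). Its value there is the derivative of the K-energy of \(X_0\) along the action, which is zero. It is therefore \(O(e^{-t})\), and \(\M(a_\tau^*\omega_\tau)\le A\) for all small \(\tau>0\), with \(A\) independent of \(\varphi\). Write \(\M_\tau\) for the K-energy of \(X_\tau\) with reference \(\omega_\tau\). By the cocycle property,
\[
 \M\bigl(a_\tau^*(\omega_\tau+dd^c\varphi)\bigr)\le A+\M_\tau(\varphi)\longrightarrow A+\M_0(\varphi)\qquad\text{as }\tau\to0.
\]
Thus \(\inf\M\le A+\inf\M_0=-\infty\).
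\end{proof}

We return to the surfaces of the introduction.

\begin{lemma}\label{lem:family}
Every \((X,H)\) has a test configuration as in Lemma~\ref{lem:deformation} whose central fibre is split, is polarized by \eqref{eq:H}, and carries the action induced by scalar multiplication on \(N\).
\end{lemma}

\begin{proof}
As in \cite[Section~2.4]{Sha26}, replace \(b_{\alpha\beta}\) by \(\tau b_{\alpha\beta}\) in \eqref{eq:affine} and add the section at infinity. This gives a smooth family of ruled surfaces over \(\C\), with the action \((w_\alpha,\tau)\mapsto(\lambda w_\alpha,\lambda\tau)\). The orbit of \(q_i\) extends to the section \(w_\alpha=\tau w_\alpha(q_i)\), which meets the central fibre on the zero section of \(N\). Blow up these eight sections, and then the curves along which the exceptional divisors meet the strict transforms of the fibres over the \(p_i\). All centres are invariant sections over \(\C\), so the family remains smooth and equivariant. Formula \eqref{eq:H} defines an invariant divisor on the total space, and it is ample on every fibre by Lemma~\ref{lem:geometry}.
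\end{proof}

\section{The K-energy of a split surface}\label{sec:split}

Throughout this section \(X\) is split, \(\omega\in c_1(H)\) is an \(S^1\)-invariant K\"ahler form, and potentials are \(S^1\)-invariant unless stated otherwise. We denote by \(A\) constants depending only on \((X,\omega)\).

\subsection{Momentum coordinates}\label{sec:momentum}

Identify \(Y\setminus C\) with \(N\) so that the \(q_i\) lie on the zero section. Let \(C_-\subset X\) be the strict transform of that section, and put \(C_+=C\). Then \(H\cdot C_\pm=2\). If \(z\) is a coordinate centred at \(p_i\) and \(w\) is a fibre coordinate of \(N\), then
\begin{equation}\label{eq:charts}
 (z,w/z),\qquad (z/w,w^2/z),\qquad (z/w^2,w),\qquad (z,1/w)
\end{equation}
are coordinates at the fixed points \(C_-\cap R_i'\), \(R_i'\cap D_i\), \(D_i\cap R_i\) and \(R_i\cap C_+\). The action has weights \(1,2,1\) along \(R_i',D_i,R_i\).

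Write \(w=e^{s/2+\sqrt{-1}\theta}\). Define the moment map \(\mu\) by \(d\mu=-2\pi\,\iota_{\partial/\partial\theta}\,\omega\) and \(\mu|_{C_-}=-2\). Along an invariant curve, \(\mu\) increases by the weight times the area. By \eqref{eq:degrees}, its values at the four points above are \(-2,-1,1,2\). The moment map \(\mu_\varphi=\mu+\partial_s\varphi\) of \(\omega_\varphi\) has the same values there. Put
\[
 I_-=(-2,-1),\qquad I_0=(-1,1),\qquad I_+=(1,2).
\]

Let \(X^\circ\) be the complement of \(C_\pm\) and of the singular fibres. Adding to \(X^\circ\) the open orbits in the curves \(R_i'\), \(D_i\), or \(R_i\) gives three open sets \(U_-,U_0,U_+\). They are the complements of the zero sections in
\[
 N_-=N\Bigl(-\sum p_i\Bigr),\qquad N_0=N\Bigl(-\tfrac12\sum p_i\Bigr),\qquad N_+=N,
\]
which have degrees \(-4,0,4\). Here \(N_\pm\) are line bundles over \(\Sigma_\pm=\Sigma\), and \(N_0\) is an orbifold line bundle over the orbifold \(\Sigma_0\) with points of order two at the \(p_i\). Its chart at \(p_i\) is given by \(z=\zeta^2\) and \(w=\zeta w_0\), modulo \((\zeta,w_0)\sim(-\zeta,-w_0)\). On every orbit in \(U_j\), the function \(\mu_\varphi\) is strictly increasing in \(s\) and takes all values in \(I_j\).

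In a chart \((\zeta,w_j)\) of \(U_j\), now with \(s=\log|w_j|^2\), we can write \(\omega=dd^c\phi(\zeta,s)\) with \(\partial_s\phi=\mu\). Define the fibrewise Legendre transform
\[
 u(\zeta,x)=\sup_s\bigl(xs-\phi(\zeta,s)-\varphi(\zeta,s)\bigr).
\]
It is smooth for \(x\in I_j\), and for all \(x\in(-2,2)\) away from the \(p_i\). The supremum is attained where \(\mu_\varphi=x\). Primes denote derivatives in \(x\), so that \(u'=s\). We set
\[
 W=u'',\qquad \omega_x=-dd^cu(\cdot,x).
\]
Then \(1/W=\partial_s^2(\phi+\varphi)\), and the coefficient of \(\omega_x\) is the Schur complement of this entry in the complex Hessian of \(\phi+\varphi\). Thus positivity of \(\omega_\varphi\) amounts to \(W>0\) and \(\omega_x>0\), and in the coordinates \((\zeta,x,\theta)\),
\begin{equation}\label{eq:volume}
 dV_\varphi=\omega_x\wedge dx\wedge\frac{d\theta}{2\pi},\qquad ds=W\,dx\quad\text{along each orbit}.
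\end{equation}
A change of chart or of \(\phi\) adds to \(u\) a function which is harmonic in \(\zeta\) and affine in \(x\). Hence \(W\) and \(\omega_x\) are globally defined on \(\Sigma_j\times I_j\).

A hat will mark the quantities attached to \(\varphi=0\). The function \(\psi=\hat u-u\) is also globally defined. Writing \(\psi_x=\psi(\cdot,x)\), we have
\begin{equation}\label{eq:psi}
 \omega_x=\hat\omega_x+dd^c\psi_x,\qquad \inf_X\varphi\le\psi\le\sup_X\varphi.
\end{equation}
Along a path of potentials, \(\dot\psi(\zeta,x)\) equals \(\dot\varphi\) at the point of the orbit where \(\mu_\varphi=x\).

\begin{lemma}\label{lem:endpoints}
In each chart of \(U_j\), the function \(u\) is bounded on \(K\times I_j\) for every compact set \(K\) in the base. As \(x\to\pm2\), we have \(\psi_x\to\varphi|_{C_\pm}\) uniformly and \(\omega_x\to\omega_\varphi|_{C_\pm}\) weakly. The area \(V(x)=\int_\Sigma\omega_x\) is
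\begin{equation}\label{eq:V}
 V(x)=\min\{6,\,10-4|x|\}.
\end{equation}
\end{lemma}

\begin{proof}
Taking \(s=0\) bounds \(u\) from below. By convexity, it remains to bound \(u(\zeta,x_*)\) from above near a given \(\zeta_0\), for each endpoint \(x_*\) of \(I_j\). This is clear if \(x_*\) is attained on the orbit over \(\zeta_0\). Otherwise the level \(\mu_\varphi=x_*\) meets the fibre over \(\zeta_0\) in a single fixed point. Take an invariant polydisc \(P\) about that point, in coordinates in which the action is linear, and a smooth invariant potential \(\tilde\phi\) of \(\omega_\varphi\) on \(P\). Then \(\partial_s\tilde\phi=\mu_\varphi-x_*\). The function \(\phi+\varphi-x_*s-\tilde\phi\) is thus pluriharmonic on \(P\cap U_j\) and constant along orbits, so it is a harmonic function of \(\zeta\) near \(\zeta_0\). We absorb it into \(\tilde\phi\). For \(\zeta\) near \(\zeta_0\), the level \(\mu_\varphi=x_*\) over \(\zeta\) lies in a fixed compact subset of \(P\), and \(-u(\zeta,x_*)\) is the value of \(\tilde\phi\) on it. This proves the bound.

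If \(x_*=\pm2\) and \(x\to x_*\), then \(-u=\tilde\phi-(x-x_*)s\) at the point where \(\mu_\varphi=x\), and \(|x-x_*|\) is comparable to \(e^{-|s|}\). Hence \(-u(\cdot,x)\) converges locally uniformly to \(\tilde\phi|_{C_\pm}\). This gives the two limits, and \(V(\pm2)=2\).

The form \(-\omega_x'=dd^cu'\) is the curvature of the Hermitian metric \(|w_j|^2e^{-u'}\) on \(N_j\). So \(V'=-\deg N_j\) on \(I_j\), which proves \eqref{eq:V} on \(I_\pm\). On \(I_0\) the area is constant, and it equals \(6\) because \(\int_{-2}^2V\,dx=H^2/2=20\).
\end{proof}

\subsection{A formula for the K-energy}\label{sec:formula}

Let \(\sigma_j\) be the hyperbolic area form of total mass one on \(\Sigma_j\), and write \(\sigma=\sigma_\pm\). The orbifold Euler characteristics are \(\chi_\pm=-14\) and \(\chi_0=-18\). The profile \eqref{eq:G} is of class \(C^1\) and satisfies
\begin{equation}\label{eq:G-equation}
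 G''=\chi_j+3V\ \text{ on }I_j,\qquad G(\pm2)=0,\qquad G'(\pm2)=\mp2.
\end{equation}
Define the energy of the reduced potential by
\[
 e(x)=\frac12\int_\Sigma\psi_x\,(\hat\omega_x+\omega_x).
\]
It is bounded by \eqref{eq:psi}, and has limits \(e(\pm2)\) by Lemma~\ref{lem:endpoints}. In integrals over \((-2,2)\), the index \(j\) is that of the interval containing \(x\).

\begin{proposition}\label{prop:formula}
We have \(E(\varphi)=\int_{-2}^2e\,dx\) and, up to an additive constant,
\begin{equation}\label{eq:formula}
\begin{aligned}
 \M(\varphi)={}&\int_{-2}^2\!\int_\Sigma\log\Bigl(\frac{\omega_x}{W\sigma_j}\Bigr)\omega_x\,dx
 -\int_{-2}^2\chi_j\Bigl(\int_\Sigma\psi_x\sigma_j-\frac eV\Bigr)dx\\
 &-\int_{-2}^2\frac{G''}{V}\,e\,dx-e(2)-e(-2).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
We apply \eqref{eq:Chen-Tian} with \(\Omega=\pi^*\sigma\wedge ds\wedge d\theta/2\pi\). In the coordinates \eqref{eq:charts}, the form \(dz\wedge dw/w\) has simple poles along \(C_\pm\), a simple zero along \(D_i\), and no other zeros or poles. Hence
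\[
 \Ric\Omega=-14\,\pi^*\sigma+[C_+]+[C_-]-\sum_i[D_i].
\]
By \eqref{eq:volume}, we have \(dV_\varphi/\Omega=\omega_x/(W\sigma)\). Comparing first variations along \(t\varphi\), and using \(\dot\psi=\dot\varphi\), we obtain
\[
 E=\int_{-2}^2e\,dx,\qquad
 E^{\pi^*\sigma}=\int_{-2}^2\!\int_\Sigma\psi_x\sigma\,dx,\qquad
 E^{[D_i]}=\frac12\int_{-1}^1\psi(p_i,x)\,dx.
\]
The factor \(1/2\) comes from the weight of the action on \(D_i\). Lemma~\ref{lem:endpoints} gives \(E^{[C_\pm]}=e(\pm2)\). Therefore, up to a constant,
\[
 \M=\int_{-2}^2\Bigl[\int_\Sigma\log\Bigl(\frac{\omega_x}{W\sigma}\Bigr)\omega_x-3e+14\int_\Sigma\psi_x\sigma\Bigr]dx
 +\frac12\sum_i\int_{-1}^1\psi(p_i,x)\,dx-e(2)-e(-2).
\]
The function \(\kappa=\log(\sigma_0/\sigma)\) satisfies \(dd^c\kappa=18\sigma_0-14\sigma-\frac12\sum_i[p_i]\). So for \(x\in I_0\),
\[
 \int_\Sigma\kappa\,\omega_x+14\int_\Sigma\psi_x\sigma+\frac12\sum_i\psi(p_i,x)
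 =18\int_\Sigma\psi_x\sigma_0+\int_\Sigma\kappa\,\hat\omega_x.
\]
The last term is independent of \(\varphi\), and it is integrable in \(x\) because \(\kappa\circ\pi\in L^1(X)\). We may thus replace \(\sigma\) and \(14\) by \(\sigma_j\) and \(-\chi_j\), and drop the terms \(\psi(p_i,x)\). Substituting \(3=(G''-\chi_j)/V\) gives \eqref{eq:formula}.
\end{proof}

Suppose that a smooth function \(\gamma(x)\) is added to \(u\). Then \(\omega_x\) and the second term of \eqref{eq:formula} do not change, while \(e\) decreases by \(\gamma V\). By \eqref{eq:G-equation}, the second line of \eqref{eq:formula} increases by
\begin{equation}\label{eq:linear}
 \int_{-2}^2G''\gamma\,dx+2\gamma(2)+2\gamma(-2)=\int_{-2}^2G\gamma''\,dx.
\end{equation}
Adding a constant to \(\varphi\), and pulling back \(\omega_\varphi\) by \(\C^*\), correspond to affine functions \(\gamma\). In particular,
\begin{equation}\label{eq:invariance}
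 \M\text{ is invariant under the }\C^*\text{-action}.
\end{equation}
This holds for all potentials, since the derivative of \(\M\) along the action is the Futaki invariant, which does not depend on the metric.

\subsection{Stretching the middle interval}\label{sec:ray}

\begin{proposition}\label{prop:ray}
There are K\"ahler potentials \(\varphi_t\), \(t\ge1\), such that
\[
 J(\varphi_t)\le At,\qquad \M(\varphi_t)\le-12\log t+A.
\]
\end{proposition}

\begin{proof}
Choose a smooth function \(\gamma\) on \(\mathbb R\) with \(\gamma''=\exp(-(1-x^2)^{-1/2})\) on \(I_0\) and \(\gamma''=0\) elsewhere. On \(X^\circ\), let \(\varphi_t\) be the potential whose Legendre transform is \(\hat u+t\gamma\). It has \(\omega_x=\hat\omega_x\) and \(W=\hat W+t\gamma''\), so \(\omega_{\varphi_t}>0\) on \(X^\circ\).

We check that \(\varphi_t\) extends to a K\"ahler potential on \(X\). For \(y\in X\), put
\[
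 r(y)=t\gamma'(\mu(y)),\qquad \Phi(y)=e^{r(y)/2}\cdot y.
\]
The map \(\Phi\) is smooth and bijective on each orbit. Its differential is invertible because \(1+\partial_sr=1+t\gamma''(\mu)\,\partial_s\mu\ge1\). So \(\Phi\) is a diffeomorphism of \(X\). Inverting the Legendre transform gives
\[
 \varphi_t(\Phi(y))=t\bigl(\mu\gamma'(\mu)-\gamma(\mu)\bigr)(y)-\int_0^{r(y)}\mu(e^{a/2}\cdot y)\,da.
\]
Hence \(\varphi_t\) is smooth on \(X\) and \(|\varphi_t|\le At\), which bounds \(J\). By \eqref{eq:volume}, we have \(\Phi^*dV_{\varphi_t}=dV_0\) on \(X^\circ\), and so on \(X\). The form \(\omega_{\varphi_t}\) is therefore semipositive and nondegenerate, that is, K\"ahler.

Since \(G\gamma''\equiv0\), formulas \eqref{eq:formula} and \eqref{eq:linear} yield
\[
 \M(\varphi_t)=-\int_{-1}^1\!\int_\Sigma\log\Bigl(1+\frac{t\gamma''}{\hat W}\Bigr)\hat\omega_x\,dx
 \le-12\log t-6\int_{-1}^1\log\gamma''\,dx+\int_{\{|\mu|<1\}}\log\hat W\,dV_0.
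\]
The integral of \(\log\gamma''\) is finite. So is the last integral, because \(1/\hat W\) is a constant multiple of the squared norm of a holomorphic vector field.
\end{proof}

\subsection{The lower bound}\label{sec:lower}

We first express the reduced metrics in terms of \(\sigma_j\). Fix \(j\), and take the first-order Taylor polynomial in \(x\) of \(\hat u\) at the midpoint of \(I_j\). Since \(V\) is affine on \(I_j\), we can correct its two coefficients by solving Poisson equations on \(\Sigma_j\). This gives local functions \(\bar u\), affine in \(x\) and transforming in the same way as \(u\), with \(-dd^c\bar u=V\sigma_j\). Then \(h=\bar u-u\) is a global function on \(\Sigma_j\times I_j\), and
\[
 \omega_x=V\sigma_j+dd^ch_x,\qquad h''=-W,\qquad h=\hat h+\psi.
\]
Let \(\|v\|^2=-\int_\Sigma v\,dd^cv\) be the Dirichlet seminorm, and define
\begin{equation}\label{eq:f}
 f(x)=-\int_\Sigma h_x\sigma_j+\frac{\|h_x\|^2}{2V},\qquad
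 \Dcal(\varphi)=\int_{-2}^2\|h_x\|^2\,dx.
\end{equation}
By Lemma~\ref{lem:endpoints}, \(\hat h\) is bounded. Hence so are \(\|\hat h_x\|^2=\int_\Sigma\hat h_x(V\sigma_j-\hat\omega_x)\) and \(\hat f\). Expanding the definition of \(e\) gives
\begin{equation}\label{eq:e-f}
 \int_\Sigma\psi_x\sigma_j-\frac eV=\frac{\|h_x\|^2-\|\hat h_x\|^2}{2V},\qquad \frac eV=\hat f-f.
\end{equation}
In particular, \(f\) is bounded for each \(\varphi\). Differentiating \eqref{eq:f} twice, with \(V''=0\) on \(I_j\), we find
\begin{equation}\label{eq:convexity}
 f''=\frac1V\int_\Sigma W\omega_x+\frac1V\Bigl\|h_x'-\frac{V'}Vh_x\Bigr\|^2\ge\frac1V\int_\Sigma W\omega_x.
\end{equation}
Thus \(f\) is convex on each of the three intervals.

\begin{proposition}\label{prop:lower}
For every invariant K\"ahler potential \(\varphi\) and every \(0<\delta\le1\),
\begin{equation}\label{eq:lower}
 \M(\varphi)\ge\Dcal(\varphi)+12\log\delta-\delta J(\varphi)-A.
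\end{equation}
\end{proposition}

\begin{proof}
Both sides are unchanged by adding constants to \(\varphi\), so assume \(\sup_X\varphi=0\). Then \(e\le0\) by \eqref{eq:psi}. Let \(\eta=\frac12(1-x^2)^2\) on \(I_0\) and \(\eta=0\) elsewhere, and put \(G_\delta=G+\delta\eta\). This function is positive on each \(I_j\).

If \(v\) is smooth, bounded and convex on \((a,b)\), then \((x-a)v'(x)\to0\) as \(x\to a\), and similarly at \(b\). We may therefore integrate by parts on each \(I_j\). Since \(G,G',\eta,\eta'\) vanish at \(\pm1\), this gives
\begin{equation}\label{eq:parts}
 \sum_j\int_{I_j}Gf''\,dx=\int_{-2}^2G''f\,dx+2f(2)+2f(-2),\qquad
 \int_{I_0}\eta f''\,dx=\int_{I_0}\eta''f\,dx.
\end{equation}

We now estimate the terms of \eqref{eq:formula}. Jensen's inequality gives \(\int_\Sigma\log(\omega_x/\sigma_j)\,\omega_x\ge V\log V\). Apply \(-\log W\ge\log a-aW\) with \(a=G_\delta/V\), and use \eqref{eq:convexity}. We obtain
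\[
 \int_\Sigma\log\Bigl(\frac{\omega_x}{W\sigma_j}\Bigr)\omega_x\ge V\log G_\delta-G_\delta f''.
\]
Here \(\int_{-2}^2V\log G_\delta\,dx=12\log\delta+\mathrm{const}\). Since \(-\chi_j/2V\ge1\), the second term of \eqref{eq:formula} is at least \(\Dcal(\varphi)-A\), by \eqref{eq:e-f}. By \eqref{eq:e-f} and \eqref{eq:parts}, the second line of \eqref{eq:formula} equals \(\sum_j\int_{I_j}Gf''\,dx\) up to a constant. Adding these, the terms containing \(Gf''\) cancel, and
\[
 \M(\varphi)\ge\Dcal(\varphi)+12\log\delta-\delta\int_{I_0}\eta''f\,dx-A.
\]
Finally, \(|\eta''|\le4\) and \(f=\hat f-e/6\) on \(I_0\). Since \(e\le0\), it follows from \eqref{eq:E-J} that
\[
 \int_{I_0}\eta''f\,dx\le A-\frac23\int_{-2}^2e\,dx=A-\frac23E(\varphi)\le J(\varphi)+A.
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
The upper bound follows from Proposition~\ref{prop:ray} with \(t=R/A\). For the lower bound, let \(\mathcal J=E^\omega-2E\). This is Aubin's functional \(I-J\), so \(\frac12J\le\mathcal J\le2J\). By \eqref{eq:lower},
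\[
 \M+2\delta\mathcal J\ge12\log\delta-A
\]
on invariant potentials. Lemma~\ref{lem:symmetrization} extends this inequality to all potentials. If \(J(\varphi)\le R\) and \(R\ge1\), the choice \(\delta=1/R\) gives \(\M(\varphi)\ge-12\log R-4-A\).
\end{proof}

\section{Metrics of almost constant scalar curvature}\label{sec:almost-csck}

\subsection{The split surfaces}

We prescribe the scalar curvature as a function of the moment map. This is the case \(\mathrm v=1\) of Lahdili's weighted cscK equation \cite{Lah19}. We use the following special case of the existence theorem of Di~Nezza--Jubert--Lahdili \cite{DJL25} and Han--Liu \cite{HL24}, which extends \cite{CC21}.

\begin{theorem}[\cite{DJL25,HL24}]\label{thm:weighted}
Let \(T\) be a maximal compact torus in the reduced automorphism group of a compact K\"ahler manifold, and let \(\omega\) be a \(T\)-invariant K\"ahler form. Let \(\mathrm w\) be a smooth nowhere vanishing function on the moment polytope, and let \(\M_{\mathrm w}\) be the functional on \(T\)-invariant potentials with first variation \(-\int\dot\varphi\,(S(\omega_\varphi)-\mathrm w(\mu_\varphi))\,dV_\varphi\). Suppose that \(\M_{\mathrm w}\) is invariant under constants and under \(T^\C\), and that
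\[
 \M_{\mathrm w}(\varphi)\ge\lambda\inf_{g\in T^\C}J(g\cdot\varphi)-B
\]
for some \(\lambda,B>0\). Then \(S(\omega_\varphi)=\mathrm w(\mu_\varphi)\) for some \(T\)-invariant K\"ahler potential \(\varphi\).
\end{theorem}

Let \(X\) be split, with the notation of Section~\ref{sec:split}. By Lemma~\ref{lem:geometry}, the circle is a maximal torus. To verify coercivity, we need an upper bound for \(J\) in terms of the reduced potentials. Away from the \(p_i\), define
\[
 Q(z,x)=\int_0^x(x-a)\hat W(z,a)\,da,\qquad b(x)=\int_\Sigma\bigl(Q(\cdot,x)-\psi_x\bigr)\sigma.
\]
The function \(Q-\psi\) differs from \(u\) by an affine function of \(x\). So it is convex in \(x\) on all of \((-2,2)\), and \(b\) is convex as well. Moreover \(Q\ge0\) and, by \eqref{eq:volume},
\begin{equation}\label{eq:Q}
 \int_\Sigma\sup_xQ\;\sigma\le\int_X(2-|\mu|)\,\Omega<\infty,
\end{equation}
where \(\Omega\) is the volume form in the proof of Proposition~\ref{prop:formula}. The integral converges because \(2-|\mu|\) vanishes quadratically along \(C_\pm\).

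\begin{lemma}\label{lem:J-bound}
For every invariant K\"ahler potential \(\varphi\),
\[
 |f(x)-b(x)|\le\|h_x\|^2+A,\qquad J(\varphi)\le A\Bigl(1+\Dcal(\varphi)+\int_{-2}^2|b|\,dx\Bigr).
\]
\end{lemma}

\begin{proof}
Since \(dd^ch_x\ge-6\sigma_j\), Green's formula on \(\Sigma_j\) bounds the \(L^1(\sigma_j)\)-distance from \(h_x\) to its mean by \(A\). We have \(\sigma\le A\sigma_j\), and \(\hat h\) is bounded. Together with \eqref{eq:Q}, this gives
\[
 \Bigl|\int_\Sigma h_x\sigma_j+b(x)\Bigr|\le A,\qquad \int_\Sigma|\psi_x|\,\sigma\le|b(x)|+A.
\]
The first assertion follows from \eqref{eq:f}. By \eqref{eq:e-f}, it shows that \(-E(\varphi)=\int_{-2}^2V(f-\hat f)\,dx\) satisfies the bound claimed for \(J\). Since \(J\le20\sup_X\varphi-E\), it remains to estimate \(\sup_X\varphi\).

On a smooth fibre, inverting the Legendre transform gives \(\varphi\le\sup_x\psi\). A concave function on \((-2,2)\) is bounded above by a universal multiple of its \(L^1\)-norm. Applying this to \(\psi-Q\), we get
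\[
 \sup_x\psi\le\sup_xQ+A\int_{-2}^2|\psi-Q|\,dx.
\]
The measure \(\frac14\pi^*\sigma\wedge\omega\) is a smooth probability measure whose image under \(\pi\) is \(\sigma\). Therefore
\[
 \sup_X\varphi\le A+\frac14\int_X\varphi\,\pi^*\sigma\wedge\omega
 \le A+\int_\Sigma\sup_x\psi\;\sigma\le A\Bigl(1+\int_{-2}^2|b|\,dx\Bigr).
 \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:almost-csck}
Let \(X\) be split. For every sufficiently small \(\delta>0\), there is an invariant K\"ahler metric \(\omega_\varphi\in c_1(H)\) with
\[
 S(\omega_\varphi)=-3+\delta\Bigl(\frac{31}{30}-\mu_\varphi^2\Bigr).
\]
\end{proposition}

\begin{proof}
Put \(k(x)=\frac{31}{30}-x^2\) and \(\mathrm w=-3+\delta k\). By \eqref{eq:V}, we have \(\int_{-2}^2kV\,dx=\int_{-2}^2xkV\,dx=0\). Comparing first variations shows that
\[
 \M_{\mathrm w}=\M+\delta\int_{-2}^2k\,e\,dx.
\]
Constants and the \(\C^*\)-action change \(e\) by an affine multiple of \(V\), so they preserve \(\M_{\mathrm w}\). They change \(b\) by an arbitrary affine function. We may therefore assume that \(b\ge b(0)=0\), and it suffices to bound \(\M_{\mathrm w}(\varphi)\) from below in terms of \(J(\varphi)\) for such potentials.

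Define \(\beta\) by \(\beta''=-kV\) and \(\beta(-2)=\beta'(-2)=0\). Then \(\beta\) is even. On \((-2,0)\), the function \(\beta''\) is first positive and then negative, and \(\beta'(0)=0\). Hence \(\beta>0\) on \((-2,2)\). Since also \(\beta''(2)>0\), there is \(\lambda_0>0\) with \(\beta(a)\ge\frac12\lambda_0(2-a)^2\) for \(0\le a\le2\). Equivalently, the inequality
\[
 \int_{-2}^2\beta''v\,dx\ge\lambda_0\int_{-2}^2v\,dx
\]
holds for \(v=(\pm x-a)_+\) with \(0\le a<2\). It then holds for \(v=b\), which is a positive superposition of these functions. By \eqref{eq:e-f} and Lemma~\ref{lem:J-bound},
\[
 \int_{-2}^2k\,e\,dx=\int_{-2}^2\beta''(f-\hat f)\,dx\ge\lambda_0\int_{-2}^2b\,dx-A\Dcal(\varphi)-A.
\]
On the other hand, \eqref{eq:lower} with parameter \(1/(1+J)\) gives \(\M\ge\Dcal-12\log(1+J)-A\). For small \(\delta\), we conclude from Lemma~\ref{lem:J-bound} that
\[
 \M_{\mathrm w}\ge\frac12\Dcal+\delta\lambda_0\int_{-2}^2b\,dx-12\log(1+J)-A\ge\lambda J-B,
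\]
with \(\lambda,B>0\) depending on \(\delta\). Since \(\mathrm w<0\), Theorem~\ref{thm:weighted} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Ampleness, the value of \(\Sbar\), and assertion (iii) follow from Lemma~\ref{lem:geometry}. Let \((X_0,H_0)\) be the split central fibre provided by Lemma~\ref{lem:family}. By Proposition~\ref{prop:almost-csck}, it carries metrics with \(|S+3|\le3\delta\) for all small \(\delta\). Lemma~\ref{lem:deformation}(i) and Lemma~\ref{lem:semistable} then prove (i). The K-energy of \(X_0\) is invariant under \(\C^*\) by \eqref{eq:invariance}, and is unbounded from below by Proposition~\ref{prop:ray}. Lemma~\ref{lem:deformation}(ii) proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all-dimensions}]
Take a surface \((X,H)\) as in Theorem~\ref{thm:main} which is not split. Let \(Z\) be a product of \(n-2\) curves of genus two, polarized by \(K_Z\) and endowed with its K\"ahler--Einstein metric. Then \(X\times Z\) has no nonzero holomorphic vector field. Product metrics have scalar curvature uniformly as close to a constant as we wish. This gives (b), and (c) follows from Lemma~\ref{lem:semistable}. On potentials pulled back from \(X\), the K-energy of \(X\times Z\) equals that of \(X\) multiplied by the volume of \(Z\). Hence (a) fails.
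\end{proof}

\appendix
\section{Symmetrization}\label{app:symmetrization}

We show here that the infimum of a twisted K-energy can be computed on invariant potentials. We use the following known facts about the finite energy spaces \((\mathcal E^p,d_p)\).
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \((\mathcal E^2,d_2)\) is a complete CAT(0) space \cite{Dar17}.
\item For \(\delta\ge0\), the functional \(\M+\delta\mathcal J\) extends to \(\mathcal E^1\) as the sum of the entropy and a \(d_1\)-continuous functional. On \(\mathcal E^2\), this extension is lower semicontinuous and geodesically convex \cite{BDL17}.
\item Sup-normalized potentials of uniformly bounded entropy form a relatively compact subset of \((\mathcal E^1,d_1)\). The Monge--Amp\`ere operator is continuous on this space, and injective modulo constants \cite{BBEGZ19}.
\end{enumerate}

\begin{lemma}\label{lem:symmetrization}
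Let the circle act holomorphically on a compact K\"ahler surface \((X,\omega)\), preserving \(\omega\), and let \(\delta\ge0\). Then \(\M+\delta\mathcal J\) has the same infimum on all K\"ahler potentials as on the invariant ones.
\end{lemma}

\begin{proof}
Write \(\mathcal F=\M+\delta\mathcal J\), and let \(\varphi\) be any K\"ahler potential. By (2), the set \(\{\mathcal F\le\mathcal F(\varphi)\}\subset\mathcal E^2\) is nonempty, closed and convex. By (1), it has a unique point \(v\) nearest to \(0\). The circle acts by isometries which fix \(0\) and preserve \(\mathcal F\), so \(v\) is invariant.

The density \(g=\omega_v^2/\omega^2\) has finite entropy. By truncation and smoothing, choose smooth positive densities \(g_k\) of the same mass, converging to \(g\) in \(L^1\) and in entropy. Average them over the circle. They still converge to \(g\) in \(L^1\), and their entropies do not increase, by Jensen's inequality. Yau's theorem gives invariant K\"ahler potentials \(v_k\) with \(\omega_{v_k}^2=g_k\omega^2\) and \(\sup_Xv_k=0\). By (3), they converge in \(d_1\) to \(v-\sup_Xv\). Hence (2) yields
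\[
 \limsup_k\mathcal F(v_k)\le\mathcal F(v)\le\mathcal F(\varphi).
 \qedhere
\]
\end{proof}

\end{document}
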